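\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\K{\mathbb{K}}
\def\M{\mathcal{M}}
\def\LL{\mathcal{L}}
\def\Sp{\mathbb{S}^2}
\def\dist{\operatorname{dist}}
\def\eps{\varepsilon}

\begin{document}

\title[Geodesic flow on Alexandrov surfaces]{Existence and Convergence of Geodesic Flows on Alexandrov Surfaces with Bounded Integral Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete surface of bounded integral curvature in the sense of Alexandrov has a geodesic flow. Almost every direction is tangent to a complete locally shortest curve, no other locally shortest curve starts in that direction, and the Liouville measure is preserved. No one-sided curvature bound is assumed, and cusps are allowed. On a closed surface the flows converge whenever the conformal factors converge in $L^1$ and the total curvatures stay bounded. This carries Reshetnyak's convergence theorem from distances to dynamics, with no $2\pi$ threshold. As an application, the geodesic flow of a Baire-typical convex surface in $\R^3$ is weakly mixing.
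\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Around 1960, Reshetnyak and Huber identified the surfaces of bounded integral curvature \cite{AZ} with the conformal metrics whose curvature is a measure. Let $(\Sigma,g_0)$ be a closed connected Riemannian surface. Let $\M(\Sigma,g_0)$ consist of the tensors $g=e^{2u}g_0$, $u\in L^1(\Sigma)$, for which
$$
\K_g=(K_{g_0}-\Delta_{g_0}u)\,dV_{g_0}
$$
is a finite signed measure. Write $d_g(x,y)$ for the infimum of $\ell_g(c)=\int_c e^u ds_{g_0}$ over piecewise smooth curves $c$ from $x$ to $y$. The closed Alexandrov surfaces of bounded integral curvature are exactly the spaces $(\Sigma,d_g)$ with $d_g$ finite. For such a surface the distance determines the conformal structure, and the area $\int e^{2u}dV_{g_0}$ is finite \cite{H,R,T,CL}.

The central tool of the theory is the following theorem. It is due to Reshetnyak in planar domains \cite{R}, and to Chen and Li on closed surfaces \cite[Theorem 1.2]{CL}.

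\begin{thm}[Reshetnyak, Chen--Li]\label{RCL}
Let $g_k=e^{2u_k}g_0\in\M(\Sigma,g_0)$ have diameter one. Suppose $\K_{g_k}=\mu^1_k-\mu^2_k$, where $\mu_k^i\geq0$ converge weakly to $\mu^i$, and $\mu^1$ has no atom of mass $\geq2\pi$. Then $u_k$ converges in $L^1$ to a function $u$, and $d_{g_k}\to d_g$ uniformly, where $g=e^{2u}g_0$.
\end{thm}

This theorem describes distances. It leaves open the two first questions about geodesics: does an Alexandrov surface have a geodesic flow, and does that flow depend continuously on the surface? A geodesic stops at a cone point of positive curvature and branches at a cone point of negative curvature. Points of both kinds may be dense, and then $u$ is unbounded above and below on every open set. Moreover, a limit of geodesics need not be a geodesic. We answer both questions affirmatively.

Let $S\Sigma$ be the circle bundle of tangent directions, with the angle measure $d\theta$ of $g_0$ on its fibres. The \emph{Liouville measure} of $g$ is
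$$
\LL_g=e^{2u}\,dV_{g_0}\,d\theta.
$$
Its null sets are the Lebesgue null sets. A \emph{geodesic} is a continuous curve $\gamma$ with $d_g(\gamma(t),\gamma(t'))=|t-t'|$ for all $t,t'$ near any given parameter. It \emph{starts in the direction} $v\in S_x\Sigma$ if $\gamma(0)=x$ and, in a smooth chart, the direction of $\gamma(t)-x$ tends to $v$ as $t\downarrow0$.

Our main result is Liouville's theorem for this class of surfaces.

\begin{thm}\label{main}
Let $(\Sigma,g_0)$ be a closed surface and let $g\in\M(\Sigma,g_0)$ have finite area. There is a set $R\subset S\Sigma$ of full measure with the following properties.
\begin{enumerate}
\item Each $v\in R$ is the starting direction of a geodesic $\gamma_v:\R\to\Sigma$. This is a regular $C^1$ curve, and its tangent directions $\phi^t_g(v)$ lie in $R$.
\item Every geodesic starting in a direction $v\in R$ is a restriction of $\gamma_v$.
\item The maps $\phi_g^t$ form a measurable flow on $R$ which preserves $\LL_g$.
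\end{enumerate}
\end{thm}

The theorem covers all closed Alexandrov surfaces of bounded integral curvature. It extends to complete noncompact ones (Corollary \ref{complete}). The corresponding convergence theorem allows the conformal class to vary.

\begin{thm}\label{conv}
Let $g_{0,k}\to g_0$ be smoothly convergent Riemannian metrics on a closed surface $\Sigma$. Let $g_k=e^{2u_k}g_{0,k}\in\M(\Sigma,g_{0,k})$ and $g=e^{2u}g_0\in\M(\Sigma,g_0)$ have finite area. Assume
$$
u_k\to u\ \text{ in }L^1(\Sigma),\qquad \sup_k|\K_{g_k}|(\Sigma)<\infty.
$$
Then for every $T>0$,
$$
\sup_{|t|\leq T}\dist\big(\phi^t_{g_k}(v),\phi^t_g(v)\big)\to0
$$
in measure on $S\Sigma$. If the measures $|\K_{g_k}|$ converge weakly, the convergence holds for almost every $v$.
\end{thm}

Here $\dist$ is any Riemannian distance on $S\Sigma$. In particular, the geodesic flows converge under the hypotheses of Theorem \ref{RCL}. Unlike that theorem, Theorem \ref{conv} allows curvature to concentrate in any amount. The bound on the total curvature is necessary, even when the distances converge uniformly; see the Appendix.

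The proofs have three steps. They are based on curves $\gamma$ which solve the geodesic equation and whose $s$-neighbourhoods satisfy
\begin{equation}\label{tube}
|\K_g|(N_s(\gamma))\leq Ms\qquad\text{for all }s>0.
\end{equation}

1) Such a curve is stable under perturbation of its initial data and under weak perturbation of the curvature (Lemma \ref{comp}). The estimate holds against \emph{every} competing solution, with no condition like \eqref{tube} on the competitor. This is what yields local minimality and uniqueness.

2) For a smooth metric, the directions whose geodesic of length $r$ violates \eqref{tube} with $M=1/r$ have Lebesgue measure $O(r^2)$. The constant depends only on the total curvature in a chart (Proposition \ref{maximal}). At the largest scale where \eqref{tube} fails, step 1) is still available. It converts the failure into a large value of a Hardy--Littlewood maximal function on phase space.

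3) A geodesic of length one consists of $1/r$ such pieces. Finiteness of the area turns the Lebesgue bound $O(r^2)$ into the bound $o(r)$ for the invariant measure. This is exactly enough to sum over the pieces, and it is the reason why cusps need no separate treatment.

Continuity of the flow allows dynamical properties to pass from polyhedra to general surfaces. Let $\mathcal C$ be the Baire space of boundaries of convex bodies in $\R^3$ with nonempty interior, with the Hausdorff metric.

\begin{thm}\label{typical}
The surfaces whose geodesic flow is weakly mixing for the Liouville measure form a residual subset of $\mathcal C$.
\end{thm}

A residual set of convex surfaces is $C^1$ and strictly convex \cite{K,G}. Hence there are strictly convex $C^1$ surfaces, arbitrarily close to any given convex surface, on which almost every geodesic is equidistributed in the unit tangent bundle. By contrast, on a typical convex surface most points, in the sense of Baire, are interior to no geodesic \cite{Z}.

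The existence of many infinite geodesics was asked by Perelman and Petrunin \cite{PP} for spaces with curvature bounded \emph{below}. The closest earlier work is that of Kapovitch, Lytchak and Petrunin \cite{KLP}. They proved Liouville's theorem for convex hypersurfaces and for surfaces with curvature bounded below. Bru\`e, Mondino and Semola \cite{BMS} extended this to all dimensions. The paper \cite{KLP} also contains an $O(r^2)$ estimate for the average area of balls on surfaces of bounded integral curvature. However, its passage from that estimate to the flow uses the lower curvature bound: geodesics do not branch, and the exponential map is onto and almost short. These facts fail already on one cone of negative curvature. Our count of bad pieces in step 3) is in the spirit of \cite{KLP}, but the rest of the argument is different.

Flows of rough vector fields are also provided by the theory of DiPerna--Lions \cite{DL} and Ambrosio \cite{Am}. The use of maximal functions in that theory is due to Crippa and De Lellis \cite{CD}. Bohun, Bouchut and Crippa \cite{BBC} treated Newtonian systems whose force is generated by a measure. These results give uniqueness among flows of bounded compression. They neither give uniqueness of individual trajectories nor relate trajectories to shortest curves. The rotation formula \eqref{rot} below comes from Reshetnyak's theory \cite{R}. The category argument for Theorem \ref{typical} follows the one used for polygonal billiards in \cite{ZK,KMS,CF}.

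Theorem \ref{typical} does not produce smooth examples. It would be interesting to know whether it holds for convex hypersurfaces of higher dimension, and to find the best rate of convergence in Theorem \ref{conv}.

\section{Preliminaries on lines of a signed measure}

We write $D_r$ for the disk of radius $r$ about $0\in\C$ and $N_s(c)$ for the closed $s$-neighbourhood of a set $c$. On $\Sigma$, neighbourhoods are taken in $g_0$. The total variation of a measure $\mu$ is $\|\mu\|$.

\subsection{The rotation formula}
For a finite positive measure $\lambda$ on $\C$, put
$$
P_\lambda(z)=\int\frac{d\lambda(\zeta)}{|z-\zeta|}.
$$
Since $\int_EP_\lambda\leq C\|\lambda\||E|^{1/2}$ for every Borel set $E$, we have
\begin{equation}\label{weak}
|\{P_\lambda>a\}|\leq C\|\lambda\|^2/a^2.
\end{equation}

For an oriented $C^1$ arc $c$, let
$$
\omega_c(\zeta)=\frac1{2\pi}\operatorname{Im}\int_c\frac{dz}{z-\zeta}\quad(\zeta\notin c),\qquad\omega_c(\zeta)=0\quad(\zeta\in c).
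$$
Suppose $c$ is a graph over some straight line and has length at most $\ell$. If $\zeta\notin c$, then $c$ misses a ray issuing from $\zeta$, so $|\omega_c|\leq1$. Combining this with the obvious bound for distant $\zeta$ gives
\begin{equation}\label{omega}
|\omega_c(\zeta)|\leq\frac{C\ell}{\ell+|\zeta-z|}\qquad\text{for every }z\in c.
\end{equation}

Let $\mu$ be a finite signed measure with compact support, and let
$$
w(z)=-\frac1{2\pi}\int\log|z-\zeta|\,d\mu(\zeta).
$$

\begin{defi}
A regular $C^1$ curve $\gamma$ in $\C$ with tangent angle $\theta$ is a {\bf line of $\mu$} if $P_{|\mu|}$ is integrable on its compact subarcs and, for all $a<b$,
\begin{equation}\label{rot}
\theta(b)-\theta(a)=\int\omega_{\gamma[a,b]}\,d\mu.
\end{equation}
\end{defi}

The integrability forces $|\mu|(\gamma)=0$. By Fubini's theorem, \eqref{rot} is the integrated form of
\begin{equation}\label{ode}
\theta'=\partial_nw,
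\end{equation}
where the prime refers to Euclidean arclength, $n=ie^{i\theta}$, and $\nabla w$ is obtained by differentiating under the integral sign. This is the geodesic equation of $e^{2w}|dz|^2$. So when $\mu$ is smooth, the lines are the usual geodesics.

Suppose a compact regular $C^1$ arc $c$ satisfies $|\mu|(N_s(c))\leq Ms$ for all $s>0$. Then $P_{|\mu|}$ is automatically integrable on $c$, because
$$
\int_c\frac{|dz|}{|z-\zeta|}\leq C(c)\log\Big(2+\frac1{\dist(\zeta,c)}\Big).
$$
Also $w|_c$ is finite and continuous, because $\int\log^+(\rho/|z-\zeta|)\,d|\mu|(\zeta)\leq M\rho$ for $z\in c$.

\subsection{Lines on a surface}
Fix finitely many isothermal charts $z$ of $g_0$, defined on a neighbourhood of $\overline D_2$, whose disks $D_{1/2}$ cover $\Sigma$. Fix $\chi\in C^\infty_0(D_2)$ with $\chi=1$ on $D_{3/2}$. For $g=e^{2u}g_0\in\M(\Sigma,g_0)$, write $g=e^{2w}|dz|^2$ in a chart. We call
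$$
\mu=-\Delta(\chi w)
$$
the \emph{local measure} of $g$. It equals $\K_g$ on $D_{3/2}$, and its logarithmic potential is $\chi w$. The interior $W^{1,1}$ estimate for $-\Delta w=\K_g$ gives
\begin{equation}\label{mass}
\|\mu\|\leq C\big(\|w\|_{L^1(D_2)}+|\K_g|(D_2)\big).
\end{equation}

We use the pointwise values of $u$ and $\nabla u$ given by Green's representation formula on $\Sigma$. A \emph{line of $g$} is a $C^1$ curve of unit $g_0$-speed which, in the disk $D_1$ of each chart, is a line of the local measure. This notion does not depend on the charts. Indeed, the Green function differs from $-\frac1{2\pi}\log|z-\zeta|$ by a smooth function, so \eqref{ode} says that the $g_0$-geodesic curvature of the curve is the normal derivative of $u$.

\begin{defi}
Let $\nu$ be a finite positive measure on $\Sigma$. A line of $g$ is {\bf $\nu$-regular} if each compact subarc $c$ admits a constant $M$ with
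$$
(|\K_g|+\nu)(N_s(c))\leq Ms\qquad\text{for all }s>0.
$$
It is {\bf regular} if this holds with $\nu=0$.
\end{defi}

Along a regular line, $u$ is finite and continuous.

\subsection{Approximation}
\begin{lem}\label{heat}
Let $g=e^{2u}g_0\in\M(\Sigma,g_0)$ have finite area. Put $u_k=e^{\Delta_{g_0}/k}u$ and $g_k=e^{2u_k}g_0$. Then $g_k$ is smooth, $u_k\to u$ and $e^{2u_k}\to e^{2u}$ in $L^1$, and $\K_{g_k}^\pm\rightharpoonup\K_g^\pm$.

If $\K_g$ has no atom of mass $\geq2\pi$, then $d_g$ is a distance inducing the topology of $\Sigma$, and $d_{e^{2\varphi}g_k}\to d_{e^{2\varphi}g}$ uniformly for every smooth $\varphi$.
\end{lem}

\begin{proof}
The density of $\K_{g_k}$ differs from $e^{\Delta_{g_0}/k}\K_g$ by a function tending uniformly to zero. Hence every weak limit of $\K^\pm_{g_k}$ is at most $\K_g^\pm$, and minimality of the Jordan decomposition gives equality. Jensen's inequality gives $e^{2u_k}\leq e^{\Delta_{g_0}/k}e^{2u}$. So the functions $e^{2u_k}$ are uniformly integrable, and they converge in $L^1$.

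The assertion about the topology is classical \cite{R}. For the last assertion, rescale the metrics to diameter one and apply Theorem \ref{RCL}. The scaling factors converge to a positive limit because $u_k$ converges in $L^1$.
\end{proof}

\section{Uniform estimates for small total curvature}

In this section $C$ denotes absolute constants, and $\eps_0<1/100$ is a sufficiently small absolute constant. The basic smallness condition on a signed measure $\mu$ and a positive measure $\lambda$ is
\begin{equation}\label{small}
|\mu|\leq\lambda,\qquad\int\frac{d\lambda(\zeta)}{1+|\zeta|}\leq\eps\leq\eps_0.
\end{equation}
Lines are preserved by similarities of $\C$, if the measure is pushed forward. So the estimates below apply at every scale.

\subsection{A comparison lemma for two lines}

\begin{lem}\label{straight}
Assume \eqref{small}. On any line of $\mu$ which meets $D_{10}$ and has length at most $20$, the tangent angle oscillates by at most $C\eps\leq1/100$.
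\end{lem}

\begin{proof}
A subarc on which the angle oscillates by at most $1$ is a graph. By \eqref{omega}, \eqref{rot} and \eqref{small}, the oscillation on such a subarc is at most $C\eps$. The lemma follows from continuity of the angle.
\end{proof}

Let $I\subset[-4,4]$ be a compact interval. Let $\gamma$ and $\sigma$ be $C^1$ graphs over $I$, contained in $D_{10}$, with slopes at most $1$. Parametrize them by the abscissa $x$, and write $\sigma(x)=\gamma(x)+iy(x)$. We assume that $\sigma$ is a line of $\mu$. About $\gamma$ we assume that, for some $0<h\leq1$ and $\delta\geq0$,
\begin{gather}
\lambda(N_s(\gamma))\leq\eps(h+s)\qquad(0\leq s\leq1),\label{tubeh}\\
\Big|\theta_\gamma(b)-\theta_\gamma(a)-\int\omega_{\gamma[a,b]}\,d\mu\Big|\leq\delta\qquad([a,b]\subset I).\label{defect}
\end{gather}
Using the vertical segment from $\gamma(x)$ to $\sigma(x)$, define
$$
\beta(x)=\int\omega_{[\gamma(x),\sigma(x)]}\,d\mu,\qquad\alpha=\theta_\sigma-\theta_\gamma-\beta.
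$$
For smooth $\mu$, the quantity $\alpha(x)$ is the angle between the two tangents after parallel transport along this segment. For a subinterval $J$, put $H_J=h+\max_J|y|$.

\begin{lem}\label{comp}
Assume \eqref{small}, \eqref{tubeh} and \eqref{defect}. Then:
\begin{enumerate}
\item[(i)] $H_I+\sup_I|\alpha|\leq C\big(h+\delta+|y(x_0)|+|\alpha(x_0)|\big)$ for every $x_0\in I$;
\item[(ii)] $H_I+\sup_I|\alpha|\leq C\big(\delta+H_J/|J|\big)$ for every subinterval $J\subset I$ of positive length;
\item[(iii)] $H_I\leq C\big(h+\delta+|y(a)|+|y(b)|\big)$ if $I=[a,b]$;
\item[(iv)] $|\beta(x)|\leq CH\log(2+1/H)$, where $H=h+|y(x)|$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{small} and \eqref{tubeh}, we have $\lambda(N_s(\gamma))\leq C\eps(h+s)$ for all $s\geq0$. Put $\rho(\zeta)=\dist(\zeta,\gamma)$. Then \eqref{small} also gives
\begin{equation}\label{far}
\int_{\{\rho\geq1\}}\frac{d\lambda}{\rho}\leq C\eps.
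\end{equation}

{\bf Step 1.} We estimate $\beta$. If $H\geq h+|y(x)|$, then \eqref{omega} gives
\begin{equation}\label{beta}
|\beta(x)|\leq C\int\frac{H}{H+|\zeta-\gamma(x)|}\,d\lambda(\zeta).
\end{equation}
Use $|\zeta-\gamma(x)|\geq\rho(\zeta)$ and \eqref{far}. The right side is then at most
$$
C\eps H+C\int_0^1\frac{H\lambda(N_s(\gamma))}{(H+s)^2}\,ds\leq C\eps H\log(2+1/H).
$$
This proves (iv).

The logarithm disappears after integration in $x$. Take $H=H_J$. Since $2|\zeta-\gamma(x)|\geq\rho(\zeta)+|x-\operatorname{Re}\zeta|$, inequality \eqref{beta} yields
$$
\int_J|\beta|\,dx\leq CH\int\log\Big(1+\frac4{H+\rho}\Big)d\lambda.
$$
Where $\rho\geq1$ the integrand is at most $4/\rho$. Where $\rho<1$ it is at most $\log5+\int_\rho^1ds/(H+s)$. Hence
\begin{equation}\label{intbeta}
\int_J|\beta|\,dx\leq CH\Big(\eps+\int_0^1\frac{\lambda(N_s(\gamma))}{H+s}\,ds\Big)\leq C\eps H_J.
\end{equation}

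{\bf Step 2.} We estimate the oscillation of $\alpha$. Let $[a,b]\subset J$. The arcs $\gamma[a,b]$ and $\sigma[a,b]$, together with the two vertical segments at their ends, form a loop which is contractible in $N_{H_J}(\gamma)$. Therefore
$$
\omega_{\sigma[a,b]}-\omega_{\gamma[a,b]}-\omega_{[\gamma(b),\sigma(b)]}+\omega_{[\gamma(a),\sigma(a)]}
$$
vanishes outside $N_{H_J}(\gamma)$. It is bounded by $4$ everywhere. Integrating it against $\mu$ gives
\begin{equation}\label{osc}
\operatorname{osc}_J\alpha\leq C\eps H_J+\delta.
\end{equation}

{\bf Step 3.} We have
\begin{equation}\label{yprime}
y'=\tan\theta_\sigma-\tan\theta_\gamma=q\,(\alpha+\beta),\qquad1\leq q\leq2.
\end{equation}
By \eqref{intbeta}, for every $x_0\in I$,
\begin{equation}\label{HI}
H_I\leq h+|y(x_0)|+2|I|\sup_I|\alpha|+C\eps H_I.
\end{equation}
By \eqref{osc}, $\sup_I|\alpha|\leq|\alpha(x_0)|+C\eps H_I+\delta$. The terms $C\eps H_I$ can be absorbed, and (i) follows.

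Next integrate \eqref{yprime} over $J=[a,b]$. This bounds the mean of $\alpha$ with respect to $q\,dx$. Together with \eqref{osc} and $|J|\leq8$, it gives
\begin{equation}\label{alphaJ}
\sup_J|\alpha|\leq\frac{|y(a)|+|y(b)|+C\eps H_J}{|J|}+\delta.
\end{equation}
Now (ii) follows from \eqref{alphaJ} and (i) with $x_0\in J$. For (iii), insert \eqref{alphaJ} with $J=I$ into \eqref{HI} with $x_0=a$, and absorb again.
\end{proof}

\subsection{A maximal inequality for tubes}
Let $\mu$ have a smooth compactly supported density. Its lines, parametrized by Euclidean arclength, define a smooth flow $\psi^t$ on $\C\times S^1$. Let $\gamma_v$ be the line with initial data $v$.

\begin{pro}\label{maximal}
Let $\lambda\geq|\mu|$ be a finite measure, and let $r>0$. The set of $v\in\C\times S^1$ such that
$$
\lambda\big(N_s(\gamma_v[-r,r])\big)>s/r\qquad\text{for some }s>0
$$
has Lebesgue measure at most $Cr^2(\|\lambda\|+\|\lambda\|^2)$.
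\end{pro}

\begin{proof}
By scaling we may take $r=1$. Fix a small absolute constant $\eps\leq\eps_0/4$. By \eqref{weak}, the vectors $v=(z,\theta)$ with $P_\lambda(z)>\eps^2$ have measure at most $C\|\lambda\|^2$. We discard them.

Let $\widetilde\lambda$ be the image of $d\lambda(\zeta)\,d\vartheta\,dt$ on $\C\times S^1\times[-3,3]$ under $(\zeta,\vartheta,t)\mapsto\psi^t(\zeta,\vartheta)$. Then $\|\widetilde\lambda\|=12\pi\|\lambda\|$. We will show that each remaining vector $v$ in our set is the centre of a ball with
\begin{equation}\label{goal}
\widetilde\lambda\big(B(v,C_1h)\big)\geq2\eps h^3,
\end{equation}
where $0<h\leq 2\eps$ and $C_1$ is absolute. By the Vitali covering lemma, the set of such centres has measure at most $C\|\lambda\|$. This will prove the proposition.

After a rigid motion, $v=(0,0)$. Then \eqref{small} holds with $\eps^2$ in place of $\eps$. By Lemma \ref{straight}, $c=\gamma_v[-1,1]$ is a graph of slope at most $C\eps^2$ over an interval $[x_-,x_+]$.

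Consider the set of $s>0$ with $\lambda(N_s(c))>\eps s$. It is nonempty by assumption. It lies in $(0,2\eps]$, because $\lambda(N_s(c))\leq(1+s)P_\lambda(0)\leq\eps^2(1+s)$. Choose $h$ in this set, larger than half its supremum. Then
\begin{equation}\label{stop}
\lambda(N_h(c))>\eps h,\qquad\lambda(N_s(c))\leq\eps(2h+s)\quad(s\geq0).
\end{equation}
Let $\gamma$ be the part of $\gamma_v$ which extends $c$ as a graph over $I=[x_--h,x_++h]$. Since $\gamma\subset N_{2h}(c)$, it satisfies \eqref{tubeh} with $4\eps$ in place of $\eps$. It satisfies \eqref{defect} with $\delta=0$.

Take any $\zeta\in N_h(c)$. Then $\zeta=\gamma(x_0)+iy_0$ with $x_0\in I$ and $|y_0|\leq2h$. Put $\beta_0=\int\omega_{[\gamma(x_0),\zeta]}\,d\mu$, so that $|\beta_0|\leq C\eps^2$. Take any angle $\vartheta$ with
\begin{equation}\label{window}
|\vartheta-\theta_\gamma(x_0)-\beta_0|\leq h,
\end{equation}
and let $\sigma$ be the line through $(\zeta,\vartheta)$. By Lemma \ref{straight}, it is a graph over $I$ of slope at most $1/10$. Lemma \ref{comp}(i) gives
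$$
|y(0)|+|\alpha(0)|\leq Ch.
$$

By \eqref{omega}, every graph $c'\subset D_{Ch}$ of length at most $Ch$ satisfies $|\omega_{c'}(\xi)|\leq C'h/|\xi|$. Hence $|\int\omega_{c'}\,d\mu|\leq C'hP_\lambda(0)\leq C'h$. Apply this first to the vertical segment at $x=0$. It gives $|\beta(0)|\leq Ch$, and so $|\theta_\sigma(0)|\leq Ch$. Then apply it to the subarcs of $\sigma$ of length at most $h$ which start at $x=0$. We conclude that the orbit $\psi^t(\zeta,\vartheta)$, $|t|\leq3$, spends time at least $h$ in $B(v,C_1h)$.

The angles in \eqref{window} fill an interval of length $2h$. So $\widetilde\lambda(B(v,C_1h))\geq2h^2\lambda(N_h(c))$, and \eqref{goal} follows from \eqref{stop}.
\end{proof}

\section{Existence and convergence of the flow}

\subsection{Stability of regular lines}
In this subsection we assume that $g=e^{2u}g_0\in\M(\Sigma,g_0)$, that $g_k=e^{2u_k}g_{0,k}\in\M(\Sigma,g_{0,k})$, and that
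\begin{equation}\label{setting}
g_{0,k}\to g_0\text{ in }C^\infty,\qquad u_k\to u\text{ in }L^1,\qquad|\K_{g_k}|\rightharpoonup\nu.
\end{equation}
For each chart $z$ of our atlas, choose isothermal charts $z_k$ of $g_{0,k}$ converging smoothly to $z$. This is possible by the continuous dependence of solutions of the Beltrami equation on the coefficient. Objects belonging to $g_k$ are read in $z_k$, and objects belonging to $g$ are read in $z$.

By \eqref{mass}, the local measures $\mu_k$ of $g_k$ have bounded mass. They converge weakly to the local measure $\mu$ of $g$. On $D_{3/2}$ we have $|\mu_k|\rightharpoonup\nu$.

\begin{lem}\label{box}
Let $\gamma$ be a $\nu$-regular line of $g$ defined on an open interval, and let $A$ be a compact subinterval. There is $r>0$, depending only on $g,\nu,\gamma,A$ and the atlas, with the following property.

Let $t_0\in A$, and take a chart with $\gamma(t_0)\in D_{1/2}$. Compose $z$ and $z_k$ with the similarity of ratio $1/r$ which sends $\gamma(t_0)$ to $0$ and its tangent to the positive real direction. In these rescaled charts:
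\begin{enumerate}
\item near $t_0$, the curve $\gamma$ is a graph over $[-4,4]$ of slope at most $1/100$;
\item there are $h_k,\delta_k\to0$ such that, for large $k$, this graph satisfies \eqref{small}, \eqref{tubeh} and \eqref{defect} with the data $\mu_k$, $\lambda=|\mu_k|$, $\eps_0$, $h_k$, $\delta_k$;
\item if graphs $\sigma_k$ converge in $C^1$ to a subarc $c$ of this graph, then $\ell_{g_k}(\sigma_k)\to\ell_g(c)$.
\end{enumerate}
\end{lem}

\begin{proof}
Item (1) holds for small $r$ since $\gamma$ is $C^1$. From now on $\gamma$ denotes the graph. Let $M$ be the regularity constant of a compact subarc slightly larger than $\gamma(A)$.

Before rescaling, disks of radius $s$ about $z_0=\gamma(t_0)$ have $\nu$-measure at most $CMs$. Therefore
$$
\limsup_k\int\frac{r\,d|\mu_k|(\zeta)}{r+|\zeta-z_0|}\leq CMr\log(1/r)+Cr\limsup_k\|\mu_k\|.
$$
By \eqref{mass}, the right side is less than $\eps_0$ when $r$ is small, in terms of the stated data only. This gives \eqref{small} after rescaling.

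After rescaling, $\nu(N_s(\gamma))\leq CMrs\leq\eps_0s/2$ for $s\leq2$, if $r$ is small. Fix $h\in(0,1)$, and apply weak convergence to the finitely many closed sets $N_{jh}(\gamma)$ with $0<jh\leq2$. It gives $|\mu_k|(N_s(\gamma))\leq\eps_0(h+s)$ for all $s\leq1$ and all large $k$. Letting $h=h_k$ tend to zero slowly gives \eqref{tubeh}.

Since $\gamma$ is a line of $\mu$, in \eqref{defect} we can take
$$
\delta_k=\sup_{a<b}\Big|\int\omega_{\gamma[a,b]}\,d(\mu-\mu_k)\Big|.
$$
Take a smooth cutoff which vanishes on $N_s(\gamma)$ and equals one outside $N_{2s}(\gamma)$. Its products with the functions $\omega_{\gamma[a,b]}$ form a bounded equicontinuous family. So their integrals against $\mu-\mu_k$ tend to zero uniformly. The remaining part is at most $(|\mu|+|\mu_k|)(N_{2s}(\gamma))$. Thus $\limsup\delta_k\leq Cs$ for every small $s$, which proves (2).

For (3), let $w_k,w$ be the logarithmic potentials of $\mu_k,\mu$. Up to the same additive constant, they are the logarithms of the conformal factors in the rescaled charts. Split the kernel as
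$$
\log|z|=\log\max(|z|,\rho)-\log^+(\rho/|z|),
$$
and accordingly write $w_k=w_k^\rho+E_k^\rho$ and $w=w^\rho+E^\rho$. For fixed $\rho$, $w_k^\rho\to w^\rho$ locally uniformly. By Fubini's theorem,
$$
\int_{\sigma_k}|E_k^\rho|\,|dz|+\int_c|E^\rho|\,|dz|\leq C\rho\,(\|\mu_k\|+\|\mu\|).
$$
Hence $w_k\circ\sigma_k\to w\circ\gamma$ in measure with respect to $dx$.

On $\sigma_k$, the function $E_k^1$ involves only the mass $\kappa_k=|\mu_k|(D_{11})\leq12\eps_0<1$. If $\kappa_k>0$, Jensen's inequality gives
$$
e^{2|E_k^1(z)|}\leq\frac1{\kappa_k}\int_{D_{11}}\max\big(1,|z-\zeta|^{-1/\pi}\big)\,d|\mu_k|(\zeta)\qquad(z\in\sigma_k).
$$
So $e^{w_k}$ is bounded in $L^2(\sigma_k)$. This gives uniform integrability, and (3) follows.
\end{proof}

\begin{pro}\label{stable}
Assume \eqref{setting}. Let $\gamma$ be a $\nu$-regular line of $g$ defined on a neighbourhood of $[0,L]$. Let $\sigma_k:[0,L]\to\Sigma$ be arbitrary lines of $g_k$ with $\dot\sigma_k(0)\to\dot\gamma(0)$. Then, uniformly for $t\in[0,L]$,
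$$
\dot\sigma_k(t)\to\dot\gamma(t),\qquad\ell_{g_k}(\sigma_k[0,t])\to\ell_g(\gamma[0,t]).
$$
\end{pro}

\begin{proof}
Take $r$ from Lemma \ref{box} with $A=[0,L]$. Divide $[0,L]$ into finitely many intervals, so short that the corresponding arcs have length at most $2$ in the rescaled charts. By induction it suffices to treat one interval, assuming convergence of the tangents at its left endpoint.

By Lemma \ref{straight}, for large $k$ the arc of $\sigma_k$ is a graph of slope at most $1/10$ over an interval $I_k\subset[-4,4]$. We apply Lemma \ref{comp} on $I_k$. At the left endpoint, both $y$ and $\theta_{\sigma_k}-\theta_\gamma$ tend to zero. By (iv), so do $\beta$ and $\alpha$ at that point. By (i), $y$ and $\alpha$ tend to zero uniformly. By (iv) again, so does $\beta$.

Thus the graphs converge in $C^1$, and so do their arclength parametrizations. The lengths converge by Lemma \ref{box}(3). This convergence is uniform in $t$, since the functions are monotone and their limit is continuous.
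\end{proof}

Taking $g_k=g$ and $\nu=|\K_g|$, we obtain:

\begin{cor}\label{unique}
A line of $g$ which has the same position and tangent as a regular line at one time coincides with it on their common open interval of definition.
\end{cor}

\subsection{Almost every direction is tangent to a regular line}

\begin{pro}\label{exist}
Let $g\in\M(\Sigma,g_0)$ have finite area, and let $\nu$ be a finite positive measure on $\Sigma$. Almost every $v\in S\Sigma$ is the initial tangent of a $\nu$-regular line of $g$ defined on all of $\R$.
\end{pro}

\begin{proof}
Let $g_k$ be the smooth metrics of Lemma \ref{heat}. Let $\gamma^k_v$ be their lines, and let $\psi_k^t(v)=\dot\gamma_v^k(t)$. The generator of $\psi_k$ is $e^{u_k}$ times the generator of the geodesic flow of $g_k$. So $\psi_k$ preserves
$$
m_k=e^{u_k}\,dV_{g_0}\,d\theta.
$$
These measures converge in total variation to $m=e^u\,dV_{g_0}\,d\theta$. Put $\nu_k=|\K_{g_k}|+|\K_g|+\nu$.

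{\bf Step 1.} We obtain tube bounds which are uniform in $k$. In each chart, apply Proposition \ref{maximal} to the local measure $\mu_k$ and to $\lambda=|\mu_k|+\nu_k|_{D_1}$. We find a constant $C_2$, independent of $k$ and of small $r$, such that the set
$$
Z_k(r)=\big\{v:\ \nu_k\big(N_s(\gamma^k_v[-r,r])\big)>C_2s/r\text{ for some }s>0\big\}
$$
has Lebesgue measure at most $C_2r^2$. Radii $s$ too large to fit in a chart cause no difficulty, since $\nu_k(\Sigma)$ is bounded.

By the Cauchy--Schwarz inequality and the uniform integrability of $e^{2u_k}$,
\begin{equation}\label{littleo}
m_k(Z_k(r))\leq|Z_k(r)|^{1/2}\Big(\int_{Z_k(r)}e^{2u_k}\Big)^{1/2}\leq r\,\tau(r),
\end{equation}
where $\tau(r)\to0$ as $r\to0$, independently of $k$.

Fix $L\geq1$ and put $Y_k(r)=\bigcup_{|j|\leq L/r}\psi_k^{-jr}Z_k(r)$. By invariance and \eqref{littleo}, $m_k(Y_k(r))\leq3L\tau(r)$. By Fatou's lemma, the vectors which lie in $Y_k(r)$ for all large $k$ have $m$-measure at most $3L\tau(r)$. Now let $r\to0$. For almost every $v$, we obtain a constant $M$ and a subsequence along which
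\begin{equation}\label{unif}
\nu_k\big(N_s(\gamma_v^k[-L,L])\big)\leq Ms\qquad\text{for all }s>0.
\end{equation}

{\bf Step 2.} We pass to the limit along this subsequence. By \eqref{unif}, at any point $z\in D_1$ of $\gamma_v^k[-L,L]$ and for small $\rho$,
$$
\int\frac{\rho\,d|\mu_k|(\zeta)}{\rho+|\zeta-z|}\leq C(M+1)\rho\log(1/\rho),
$$
with $C$ independent of $k$. Lemma \ref{straight}, applied at scale $\rho$, shows that the tangents of the curves $\gamma_v^k$ are equicontinuous. A further subsequence therefore converges in $C^1[-L,L]$ to a curve $\gamma$.

For each $s>0$ and large $k$, \eqref{unif} gives $\nu_k(N_s(\gamma))\leq2Ms$. In particular $(|\K_g|+\nu)(N_s(\gamma))\leq2Ms$. On short subarcs, the functions $\omega_{\gamma_v^k[a,b]}$ are bounded by one, and they converge to $\omega_{\gamma[a,b]}$ uniformly outside $N_s(\gamma)$. Letting $k\to\infty$ and then $s\to0$, we see that \eqref{rot} passes to the limit. So $\gamma$ is a $\nu$-regular line of $g$ on $[-L,L]$.

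Finally let $L$ run through the integers. The resulting lines fit together by Corollary \ref{unique}.
\end{proof}

\subsection{Liouville's theorem and convergence of the flows}\label{flow}
Let $g$ have finite area, and keep the notation of the last proof. Let $R_0$ be the set of initial tangents of regular lines defined on $\R$. It has full measure. By Corollary \ref{unique}, moving along these lines defines a flow $\psi^t$ on $R_0$.

By Lemma \ref{heat}, assumption \eqref{setting} holds with $\nu=|\K_g|$. Proposition \ref{stable} then shows that $\psi_k^t(v)\to\psi^t(v)$ for every $v\in R_0$. In particular, $\psi$ is measurable. For continuous $F$, let $k\to\infty$ in
$$
\int F\circ\psi_k^t\,dm_k=\int F\,dm_k.
$$
This shows that $\psi^t$ preserves the finite measure $m$.

The $g$-length of the line through $v$ over the time interval $[0,1]$ is a positive measurable function of $v$. By Poincar\'e recurrence, almost every line therefore has infinite $g$-length in both directions. Let $R=R(g)\subset R_0$ be the invariant set of vectors with this property. For $v\in R$, let $\gamma_v:\R\to\Sigma$ be its line, now parametrized by $g$-length. Since $u$ is continuous along it, $\gamma_v$ is a regular $C^1$ curve. Let $\phi_g^t(v)$ be its tangent direction at time $t$.

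\begin{proof}[Proof of Theorem \ref{main}(3)]
Proposition \ref{stable} includes the convergence of lengths. So the smooth geodesic flows satisfy $\phi^t_{g_k}(v)\to\phi^t_g(v)$ for every $v\in R$, locally uniformly in $t$. They preserve $\LL_{g_k}$, and $\LL_{g_k}\to\LL_g$ in total variation. Passing to the limit as above, we see that $\phi_g$ is measurable and preserves $\LL_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conv}]
Let $g_k$ now be the metrics in the statement. Suppose first that $|\K_{g_k}|\rightharpoonup\nu$. Almost every $v$ lies in $R(g)$ and in all the sets $R(g_k)$. By Proposition \ref{exist} and Corollary \ref{unique}, for almost every $v$ the line of $g$ through $v$ is also $\nu$-regular. For such $v$, Proposition \ref{stable}, applied in both time directions, gives the asserted convergence.

In general, every subsequence has a further subsequence along which $|\K_{g_k}|$ converges weakly. This gives convergence in measure.
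\end{proof}

\section{Regular lines and shortest curves}

\subsection{Minimality and uniqueness}
It remains to identify the curves $\gamma_v$ with the geodesics of the distance $d_g$. The following proposition proves parts (1) and (2) of Theorem \ref{main}.

\begin{pro}\label{short}
Let $g\in\M(\Sigma,g_0)$ have finite area. Let $\gamma:\R\to\Sigma$ be a regular line, parametrized by $g$-length. Then $\gamma$ is a geodesic. Every geodesic $\sigma:[0,T)\to\Sigma$ starting in the direction of $\dot\gamma(0)$ coincides with $\gamma$ on $[0,T)$.
\end{pro}

\begin{proof}
{\bf Step 1.} We localize near a point $p$ of $\gamma$. There is no atom of $\K_g$ at $p$. Multiply $u$ by a cutoff which takes values in $[0,1]$, equals one near $p$, and is supported in a disk containing no atom of mass $\geq2\pi$. The new metric has finite area and no such atom, so its distance induces the topology of $\Sigma$. Hence, for both metrics, almost minimizing curves between points close to $p$ stay in the region where the metrics agree. The two distances therefore coincide near $p$.

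Both assertions will be checked locally. So we may assume that $\K_g$ has no atom of mass $\geq2\pi$. Let $g_k$ be as in Lemma \ref{heat}. We work in the rescaled chart of Lemma \ref{box} centred at $p$, with $\nu=|\K_g|$.

{\bf Step 2.} We prove minimality. Take $a<b$ close to the parameter of $p$. Let $\sigma_k$ be a shortest $g_k$-curve from $\gamma(a)$ to $\gamma(b)$. Since $d_{g_k}\to d_g$ uniformly, $\sigma_k\subset D_1$ for large $k$.

By Lemma \ref{straight}, a line contained in $D_1$ has length at most $3$, and its tangents make an angle of at most $1/100$ with its chord. So $\sigma_k$ is a graph of slope at most $1/10$ over the same interval as $\gamma[a,b]$. Lemma \ref{comp}(iii) gives uniform convergence $\sigma_k\to\gamma[a,b]$. Parts (ii) and (iv) improve this to $C^1$ convergence. By Lemma \ref{box}(3),
$$
d_g(\gamma(a),\gamma(b))=\lim_k\ell_{g_k}(\sigma_k)=\ell_g(\gamma[a,b])=b-a.
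$$

{\bf Step 3.} We show that every $d_g$-shortest arc $c$ is a limit of smooth geodesics. Choose a smooth $\varphi\geq0$ whose zero set is $c$. For $\eta>0$, put $g^\eta=e^{2\eta\varphi}g$.

The ratio $d_{g^\eta}/d_g$ tends to $e^{\eta\varphi(x)}$ as both points tend to $x$. So the $d_{g^\eta}$-length of a curve is the integral of $e^{\eta\varphi}$ against its $d_g$-length. It follows that $c$ is the only $d_{g^\eta}$-shortest arc between its endpoints. By Lemma \ref{heat} and the Arzel\`a--Ascoli theorem, the shortest arcs of $e^{2\eta\varphi}g_k$ between these endpoints converge to $c$ in the Hausdorff distance.

Now let $\eta\to0$ and take a diagonal sequence. We obtain smooth metrics $g_k'$ satisfying \eqref{setting} with $\nu=|\K_g|$, and $g_k'$-geodesic arcs $\sigma_k\to c$ which have the same endpoints as $c$.

{\bf Step 4.} We prove uniqueness. Let $t_0$ be the supremum of the times $t$ such that $\sigma=\gamma$ on $[0,t]$. Suppose $t_0<T$, and localize at $p=\gamma(t_0)$. Let $c$ be the restriction of $\sigma$ to $[\max(0,t_0-\tau),t_0+\tau]$, with $\tau$ so small that $c$ is shortest and lies in $D_{1/2}$. Take $g_k'$ and $\sigma_k$ from Step 3. The scale in Lemma \ref{box} does not depend on the approximating sequence, so that lemma applies to $g_k'$ in the same chart.

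By Lemma \ref{straight}, every chord of $\sigma_k$ makes an angle of at most $1/100$ with the chord joining its endpoints. The same then holds for $c$. The arc $c$ either contains a subarc of $\gamma$ or is tangent to $\gamma$ at $p$. So these chords are almost horizontal. Thus $c$ and $\sigma_k$ are graphs of slope at most $1/10$ over one interval $I$, and $\sigma_k\to c$ uniformly.

Write $c(x)=\gamma(x)+iy(x)$, with both curves parametrized by the abscissa. Apply Lemma \ref{comp}(ii) to $\sigma_k$ and let $k\to\infty$. This gives
$$
\max_I|y|\leq\frac C{|J|}\max_J|y|\qquad\text{for every subinterval }J\subset I.
$$
If $t_0>0$, choose $J$ on which $y=0$. If $t_0=0$, then $y(x)=o(x)$ as $x\downarrow0$; take $J=[0,x]$ and let $x\to0$. In both cases $y\equiv0$.

So $c$ is a subarc of $\gamma$. Both curves have unit speed, and hence they agree beyond $t_0$. This contradicts the choice of $t_0$.
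\end{proof}

\subsection{Complete noncompact surfaces}

\begin{cor}\label{complete}
The conclusions of Theorem \ref{main} hold on every complete Alexandrov surface of bounded integral curvature without boundary.
\end{cor}

\begin{proof}
Write the surface as $(\Sigma,d_g)$ with $g=e^{2u}g_0$. The curvature and the area are locally finite, and closed bounded sets are compact. Exhaust $\Sigma$ by compact smooth subsurfaces $\Omega_j$. Embed a neighbourhood of $(\Omega_j,g_0)$ in a closed Riemannian surface, and multiply $u$ by a cutoff supported in that neighbourhood. This produces a metric $g_j$ of finite area on a closed surface, equal to $g$ near $\Omega_j$.

Almost every $v$ belongs to $R(g_j)$ for all large $j$. By Corollary \ref{unique}, the corresponding lines agree as long as they stay in $\Omega_j$. For given $T$, the lines of length at most $T$ issuing from a fixed compact set stay in $\Omega_j$ once $j$ is large. Hence they define complete curves $\gamma_v$. Moreover, $\phi_g^t=\phi^t_{g_j}$ almost everywhere over that compact set for $|t|\leq T$. This gives the invariance of $\LL_g$. Minimality and uniqueness were proved by local arguments, so they carry over.
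\end{proof}

\section{The geodesic flow of a typical convex surface}

\subsection{Convergence of conformal parametrizations}
We use two classical facts about convex surfaces \cite{A2}. First, the intrinsic metric has bounded integral curvature, and the curvature of a Borel set is the area of its spherical image. Second, intrinsic distances converge under Hausdorff convergence in $\mathcal C$.

Let $g_0$ be the round metric on $\Sp$, and let $e_1,e_2,e_3\in\Sp$ be the coordinate vectors. For $X\in\mathcal C$ there are a metric $g_X\in\M(\Sp,g_0)$ and an orientation preserving isometry $f_X:(\Sp,d_{g_X})\to X$. The distance determines the conformal structure, so the pair is unique up to a M\"obius transformation. We fix it by requiring that $f_X(e_i)$ lie on the ray in the direction $e_i$ from the centroid of the body bounded by $X$.

\begin{lem}\label{cont}
Let $X_k\to X$ in $\mathcal C$, and write $g_{X_k}=e^{2u_k}g_0$ and $g_X=e^{2u}g_0$. Then $u_k\to u$ and $e^{2u_k}\to e^{2u}$ in $L^1$.
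\end{lem}

\begin{proof}
Write $f_k=f_{X_k}$ and $g_k=g_{X_k}$. We first show that the maps $f_k:\Sp\to\R^3$ are equicontinuous. The areas are bounded. So, by the Cauchy--Schwarz inequality in polar coordinates, for each $x$ and small $\delta$ there is $\rho\in(\delta,\sqrt\delta)$ with
$$
\ell_{g_k}(\partial B_\rho(x))\leq C|\log\delta|^{-1/2}.
$$
The surfaces $X_k$ are uniformly bi-Lipschitz to $\Sp$ by radial projection. Hence the Jordan curve $f_k(\partial B_\rho(x))$ bounds a disk of small diameter, whose complement contains at least two of the points $f_k(e_i)$. The ball $B_\rho(x)$ contains at most one $e_i$. So its image is the small disk, which proves equicontinuity.

All the $X_k$ with $k$ large enclose a fixed ball and lie in a fixed ball. Therefore the outer normals over any set of sufficiently small diameter lie in a spherical cap of area at most $2\pi-\eta$, with $\eta>0$ fixed. By equicontinuity, no weak limit of the positive measures $\K_{g_k}$ has an atom of mass $\geq2\pi$.

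The diameters converge to a positive limit. By Theorem \ref{RCL}, every subsequence has a further subsequence along which $u_k\to u'$ in $L^1$, $d_{g_k}\to d_{e^{2u'}g_0}$ uniformly, and $f_k\to f$ uniformly. The limit $f$ is a normalized, orientation preserving isometry from $d_{e^{2u'}g_0}$ onto $X$. Uniqueness gives $u'=u$.

Finally, $u_k\to u$ in $L^1$, uniform convergence of the distances to a distance, and a bound on $\K^-_{g_k}(\Sp)$ together imply $e^{2u_k}\to e^{2u}$ in $L^1$ \cite[Corollary 4.14]{CL}.
\end{proof}

\subsection{Approximation by rational polytopes}

\begin{lem}\label{rational}
Let $P\in\mathcal C$ be a polytope. For all large primes $N$ there are polytopes $P_N\to P$ whose vertex curvatures lie in $(2\pi/N)\mathbb Z$.
\end{lem}

\begin{proof}
Let $P$ have $n$ vertices, and fix an interior point $o$. Keep one vertex fixed and move the others slightly along their rays from $o$. By Alexandrov's theorem \cite[\S9.1]{A1}, a convex polytope with vertices on given rays from an interior point is determined by its vertex curvatures, up to homothety.

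So the curvatures define a continuous injective map from an open subset of $\R^{n-1}$ into the hyperplane $\{\sum\kappa_i=4\pi\}$. By invariance of domain, this map is open. The points of $(2\pi/N)\mathbb Z^n$ in the hyperplane become dense as $N\to\infty$.
\end{proof}

We also need the theorem of Chaika and Forni \cite{CF}: \emph{on any closed connected translation surface, for almost every pair of directions, the product of the two straight-line flows is ergodic for the product of the area measures.}

\begin{proof}[Proof of Theorem \ref{typical}]
By means of $f_X$, all the flows $\phi_X$ act on the same space $S\Sp$. Let $\LL_X$ be the Liouville measure, normalized to have mass one. Choose a dense sequence $F_j$ in $C(S\Sp\times S\Sp)$, and put
$$
Q_j(X,T)=\iint\Big|\frac1T\int_0^TF_j(\phi_X^tv,\phi_X^tv')\,dt-\iint F_j\,d\LL_X\,d\LL_X\Big|\,d\LL_X(v)\,d\LL_X(v').
$$
The total curvature of every convex surface is $4\pi$. So by Lemma \ref{cont} and Theorem \ref{conv}, $Q_j(\cdot,T)$ is continuous on $\mathcal C$. Hence the sets
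$$
U_{j,n}=\{X:\ Q_j(X,T)<1/n\text{ for some }T\geq n\}
$$
are open. If $X$ lies in all of them, the mean ergodic theorem shows that $\phi_X\times\phi_X$ is ergodic. That is, $\phi_X$ is weakly mixing.

It remains to show that $U_{j,n}$ is dense. Let $X=P_N$ be as in Lemma \ref{rational}. Its vertex curvatures lie in $(0,2\pi)$ and $N$ is prime. So the holonomy group of $X$ minus its vertices is the rotation group of order $N$. The associated $N$-fold branched cover is a closed connected translation surface.

Up to a null set, $S\Sp$ is the union of invariant surfaces $E_\theta$, each a copy of this cover. The flow on $E_\theta$ is the straight-line flow in direction $\theta$. The surface $E_\theta$ meets the fibre over each nonvertex point in $N$ equally spaced directions. The measure $\LL_X$ is the average of the normalized area measures $m_\theta$ on the $E_\theta$.

By the theorem of Chaika and Forni, for almost every $(\theta,\theta')$ the time averages of $F_j$ on $E_\theta\times E_{\theta'}$ converge almost everywhere to $\iint F_j\,dm_\theta\,dm_{\theta'}$. This number differs from $\iint F_j\,d\LL_X\,d\LL_X$ by at most the oscillation of $F_j$ under rotations of its two arguments through angles at most $2\pi/N$. Angles for $g_X$ and $g_0$ agree, so this oscillation does not depend on $X$. It tends to zero as $N\to\infty$.

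Thus $P_N\in U_{j,n}$ for large $N$. Since polytopes are dense in $\mathcal C$, so is $U_{j,n}$.
\end{proof}

\section{Appendix}

\subsection{Necessity of the curvature bound}
We show that Theorem \ref{conv} fails without the bound on the total curvature, even if the distances converge uniformly.

Let $g_0$ be the flat metric on $\C/\mathbb Z^2$. Let $U\geq0$ be a smooth radial function supported in $\overline D_{1/4}$, with $U'(\rho)<0$ for $0<\rho<1/4$. Place $k$ rescaled copies of $U$ along the horizontal circle:
$$
u_k(z)=\sum_{j=0}^{k-1}U(kz-j),\qquad g_k=e^{2u_k}g_0.
$$
Then $u_k\to0$ in $L^1$, and $|\K_{g_k}|(\Sigma)=k\|\Delta U\|_{L^1}$. We have $g_k\geq g_0$, and $u_k$ is bounded and supported in a strip of width $O(1/k)$. Any flat segment of bounded length can be rerouted along the edges of this strip at a cost of $O(1/k)$. Hence $d_{g_k}\to d_{g_0}$ uniformly.

Consider a vertical ray which enters $D_{1/4}$ close to its edge, in the metric $e^{2U}|dz|^2$. By Clairaut's relation, $\langle n,z\rangle$ keeps its sign along the ray. So by \eqref{ode} the ray is deflected through a small nonzero angle. An open set of nearby rays is deflected by at least some $\vartheta_0>0$, and these rays meet no other disk of the row.

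Now consider the directions based in $\{-1/4<\operatorname{Im}z<-1/8\}$. By periodicity and scale invariance, those which $g_k$ deflects by at least $\vartheta_0$ at time $1/2$ have measure bounded below independently of $k$. The flat flow does not change directions. Therefore $\phi_{g_k}^{1/2}$ does not converge to $\phi_{g_0}^{1/2}$ in measure.

\begin{thebibliography}{99}

\bibitem{A1} A. D. Alexandrov, \emph{Convex Polyhedra}, Springer, 2005.

\bibitem{A2} A. D. Alexandrov, \emph{Selected Works, Part II: Intrinsic Geometry of Convex Surfaces}, Chapman \& Hall/CRC, 2006.

\bibitem{AZ} A. D. Alexandrov and V. A. Zalgaller, \emph{Intrinsic Geometry of Surfaces}, Amer. Math. Soc., 1967.

\bibitem{Am} L. Ambrosio, Transport equation and Cauchy problem for BV vector fields, Invent. Math. 158 (2004).

\bibitem{BBC} A. Bohun, F. Bouchut and G. Crippa, Lagrangian flows for vector fields with anisotropic regularity, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016).

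\bibitem{BMS} E. Bru\`e, A. Mondino and D. Semola, The metric measure boundary of spaces with lower Ricci curvature bounds, Geom. Funct. Anal. 33 (2023).

\bibitem{CF} J. Chaika and G. Forni, Weakly mixing polygonal billiards, arXiv:2003.00890.

\bibitem{CL} J. Chen and Y. Li, Uniform convergence of metrics on Alexandrov surfaces with bounded integral curvature, arXiv:2208.05620.

\bibitem{CD} G. Crippa and C. De Lellis, Estimates and regularity results for the DiPerna--Lions flow, J. Reine Angew. Math. 616 (2008).

\bibitem{DL} R. J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. 98 (1989).

\bibitem{G} P. M. Gruber, Die meisten konvexen K\"orper sind glatt, aber nicht zu glatt, Math. Ann. 229 (1977).

\bibitem{H} A. Huber, Zum potentialtheoretischen Aspekt der Alexandrowschen Fl\"achentheorie, Comment. Math. Helv. 34 (1960).

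\bibitem{KLP} V. Kapovitch, A. Lytchak and A. Petrunin, Metric-measure boundary and geodesic flow on Alexandrov spaces, J. Eur. Math. Soc. 23 (2021).

\bibitem{KMS} S. Kerckhoff, H. Masur and J. Smillie, Ergodicity of billiard flows and quadratic differentials, Ann. of Math. 124 (1986).

\bibitem{K} V. Klee, Some new results on smoothness and rotundity in normed linear spaces, Math. Ann. 139 (1959).

\bibitem{PP} G. Perelman and A. Petrunin, Quasigeodesics and gradient curves in Alexandrov spaces, preprint, 1994.

\bibitem{R} Yu. G. Reshetnyak, Two-dimensional manifolds of bounded curvature, in \emph{Geometry IV}, Encyclopaedia Math. Sci. 70, Springer, 1993.

\bibitem{T} M. Troyanov, On Alexandrov's surfaces with bounded integral curvature, arXiv:2201.03354.

\bibitem{Z} T. Zamfirescu, Many endpoints and few interior points of geodesics, Invent. Math. 69 (1982).

\bibitem{ZK} A. N. Zemlyakov and A. B. Katok, Topological transitivity of billiards in polygons, Math. Notes 18 (1975).

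\end{thebibliography}

\end{document}
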